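\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[centering,margin=2.7cm]{geometry}
\usepackage{hyperref}

\newcommand{\ssec}{\subsection}
\newcommand{\sssec}{\subsubsection}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\OK}{\mathscr{O}_K}
\newcommand{\OL}{\mathscr{O}_L}
\DeclareMathOperator{\Sing}{\mathsf{D_{sg}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\id}{id}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
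\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem*{unthm}{Theorem}
\theoremstyle{definition}
\newtheorem{quest}[subsubsection]{Question}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Vanishing cycles and singularity categories]{Vanishing cycles and the size of objects in singularity categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a regular scheme of dimension $n$, flat over a discrete valuation ring, with one isolated non-smooth point. Let $\mu$ be the total dimension of its $\ell$-adic vanishing cycles. We prove that every nonzero object in the singularity category of the special fiber has stable Betti number at least $\frac12\exp\bigl(n/(8\lceil\mu^{2/n}\rceil)\bigr)$.

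The same method establishes the exponential growth predicted by Buchweitz, Greuel and Schreyer, with a smaller base, for hypersurfaces of any fixed degree over any field. In particular, on a smooth complex hypersurface of fixed degree, the rank of a non-split arithmetically Cohen--Macaulay bundle is at least exponential in the dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\ssec{The problem}

\sssec{}\label{setting}
Let $S=\Spec(\OK)$ be the spectrum of a complete discrete valuation ring with algebraically closed residue field $k$, and let $\ell$ be a prime invertible in $k$. Consider a regular flat $S$-scheme $X$ of finite type and pure relative dimension $n-1$, smooth away from a closed point $x$ of its special fiber $X_s$.

Two objects measure the failure of smoothness at $x$. One is the representation $\Phi$ of the inertia group on the $\ell$-adic vanishing cycles, which sit in degree $n-1$. The other is the singularity category $\Sing(X_s)$, the quotient of bounded coherent complexes by perfect ones.

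\sssec{}
Much is known about passing from the category to the representation. Blanc--Robalo--To\"en--Vezzosi \cite{brtv} recover the inertia invariants of $\Phi$ from $\Sing(X_s)$. Beraldo--Pippi \cite{bp23} recover vanishing cohomology with its inertia action, by bringing in the base changes $X_T$ along all finite extensions of traits $T\to S$. In \cite{bp24} they go on to prove the Deligne--Milnor formula, which identifies the total dimension
\[
 \mu:=\dim\Phi+\Sw\Phi
\]
with the Milnor number of $X/S$ at $x$.

This paper goes the other way: we use $\mu$ to constrain the individual objects of $\Sing(X_s)$.

\sssec{}
The local ring of $X_s$ at $x$ is a hypersurface ring. By \cite{eis}, the Betti numbers of a bounded coherent complex $\cF$ are therefore eventually constant. We set
\[
 \size(\cF):=\dim_k\Tor_i^{\cO_{X_s,x}}(\cF_x,k),\qquad i\gg0.
\]
This is the size of the reduced matrix factorization attached to $\cF$, and it vanishes exactly when $\cF$ is zero in $\Sing(X_s)$. The same definition applies to $\Sing(X_T)$.

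\sssec{}
Buchweitz, Greuel and Schreyer \cite{bgs} conjectured that an isolated hypersurface singularity in $n$ variables has no small objects. Precisely, a non-free maximal Cohen--Macaulay module should have rank at least $2^{\lfloor (n-3)/2\rfloor}$, so that a reduced matrix factorization should have size at least $2^{\lfloor (n-1)/2\rfloor}$. For cones, this is a conjecture about vector bundles without intermediate cohomology (ACM bundles) on smooth projective hypersurfaces.

The conjecture is known for quadrics \cite{beh}, and Erman \cite{er21} proved it for graded factorizations of generic forms. Bundles of small rank are studied in \cite{krr}, among other places. For an arbitrary equation, the classical lower bound of Bruns \cite{bruns} is linear in $n$. Already the order of growth is thus at issue.

\begin{quest}\label{question}
Is the size of a nonzero object of the singularity category at least exponential in $n$?
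\end{quest}

\ssec{Main results}

We show that the answer is yes whenever the number of vanishing cycles is itself at most exponential in $n$.

\begin{mainthm}\label{thm A}
Let $X/S$ be as in \ref{setting}. Let $\cF$ be a nonzero object of $\Sing(X_s)$, or of $\Sing(X_T)$ for a finite extension of traits $T\to S$. Then
\[
 \size(\cF)\ \ge\ \frac12\exp\left(\frac{n}{8\lceil \mu^{2/n}\rceil}\right).
\]
\end{mainthm}

There is no condition on the characteristics or on the ramification of $\Phi$.

\sssec{}
Singularities given by equations of bounded degree are of this kind. To state the resulting bounds, put
\[
 \gamma(b):=\left(\frac{(b+1)^{b+1}(b-1)^{b-1}}{b^{2b}}\right)^{1/4}
 =\exp\left(\frac14\int_0^1\log\frac{b+t}{b-t}\,dt\right)
\]
for integers $b\ge1$. The integrand is at least $2t/b$, so $\gamma(b)\ge \exp(1/(4b))>1$. Note that $\gamma(1)=\sqrt2$.

\begin{mainthm}\label{thm B}
Let $k$ be any field and $f\in k[x_1,\dots,x_n]$ a polynomial of degree $d\ge2$, singular at the origin. Let $c$ be the codimension in $\mathbb A^n$, at the origin, of the locus $f=\partial_1f=\dots=\partial_nf=0$. Put $\delta=d-1$ if $d$ is invertible in $k$, and $\delta=d$ otherwise.
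\begin{enumerate}
\item Every reduced matrix factorization of $f$ over $k[[x_1,\dots,x_n]]$ has size at least $\frac12\exp\bigl(c/(8d^2)\bigr)$.
\item If $f$ is homogeneous, every such factorization, graded or not, has size at least $\frac12\gamma(\delta)^c$.
\item If $n\ge3$ and $f$ is a form defining a smooth hypersurface in $\bP^{n-1}_k$, then an ACM bundle on this hypersurface either is a sum of line bundles $\cO(j)$ or has rank at least $\gamma(\delta)^n/(2d)$.
\end{enumerate}
\end{mainthm}

For a nondegenerate complex quadric in an even number of variables, (2) gives the exact minimum $2^{n/2-1}$.

\sssec{}
Both theorems follow from a statement in which the equation $f$ no longer matters. Below, $\overline J$ is the integral closure of an ideal $J$ and $e(J)$ is its multiplicity. See \ref{mf} for the remaining terminology.

\begin{mainthm}\label{thm C}
Let $(Q,\m)$ be a regular local ring of dimension $n\ge1$. Let $M$ be a reduced matrix factorization of size $s$ of some element of $Q$, killed by an $\m$-primary ideal $J$. Let $b\ge 1$ be an integer.
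\begin{enumerate}
\item If $\m^b\subseteq\overline J$, then $2s^2\ge \frac{1}{b\sqrt n}\exp\bigl(\frac{n-1}{2b}\bigr)$. If moreover $Q$ contains a field, then $2s\ge\gamma(b)^n$.
\item If $Q$ contains a field, then $2s\ge\gamma(b)^m$ for every $1\le m\le n$ such that $e(J)<b^{n-m+1}$. Moreover,
\[
 2s\ \ge\ \exp\left(\frac{n}{8\lceil e(J)^{2/n}\rceil}\right).
\]
\end{enumerate}
\end{mainthm}

\begin{rem}
These results fall short of the conjecture of \cite{bgs}. Except for quadrics, the base of our exponential is smaller than $\sqrt2$, and it tends to $1$ as $\mu^{1/n}$ grows. Question \ref{question} is therefore not settled here when $\mu^{1/n}$ is unbounded. Appendix \ref{appendix} gives a partial result in that range.
\end{rem}

\ssec{Strategy of the proof of Theorem \ref{thm C}}

\sssec{}
We work with the complex $\End(M)$, whose terms have rank $2s^2$. The identity of $M$ is a cycle of this complex and also a minimal generator. Multiplying null-homotopies for a system of parameters $g_1,\dots,g_n\in J$, we extend it to a chain map
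\[
 \Kos(g_1,\dots,g_n)\to\End(M).
\]
Nothing else about $M$ will be used.

\sssec{}
On the blow-up of $\m$, the generator of the Koszul complex becomes zero in cohomology once we allow poles of order $nb$ along the exceptional divisor $\bP^{n-1}$. The same then holds for the identity of $M$. Tensoring with a suitable vector bundle $U$ on $\bP^{n-1}$ and filtering by the order of the pole gives
\[
 h^0(U)\ \le\ 2s^2\sum_{j=1}^{nb}\sum_i h^i\bigl(U(-j)\bigr).
\]

\sssec{}
It remains to find a bundle with many sections whose first $nb$ negative twists have little cohomology. This amounts to finding a polynomial of degree $n-1$ that is large at $0$ and small at $1,\dots,nb$. As the polynomial needs to be small only at \emph{integers}, the ratio can be exponential in $n/b$.

\begin{rem}
Several ingredients are borrowed. The bundles $U$, and the idea of pairing a free complex with their cohomology, are due to Eisenbud--Schreyer \cite{es}; see also \cite{ee}. Erman \cite{er10} used their theory to bound from below the Betti numbers of graded modules of small regularity. The argument on the blow-up is the one behind the Brian\c con--Skoda theorem of Lipman--Teissier \cite{lt}, in a derived form close to that of \cite{mmrs}. The exponential gap between the values of a polynomial at equally spaced points and its values nearby is a classical phenomenon \cite{cr}.
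\end{rem}

\section{Preliminaries}

\ssec{Notations}

\sssec{}
Throughout, $(Q,\m,k)$ is a regular local ring of dimension $n$. Complexes are indexed cohomologically. A complex of finite free $Q$-modules is \emph{minimal} if its differential vanishes modulo $\m$. For $g=(g_1,\dots,g_n)$, the Koszul complex $\Kos(g)$ lies in degrees $[-n,0]$, and $1$ denotes its generator in degree $0$. The cohomology of a complex of sheaves means its hypercohomology.

\sssec{}\label{reduction}
There is a flat local extension $Q\to Q'$, with $\m Q'$ maximal, such that $Q'$ is complete with algebraically closed residue field. It preserves the hypotheses and the numerical invariants of Theorem \ref{thm C}. \emph{We assume from now on that $Q$ is complete and $k$ is algebraically closed.}

\ssec{Matrix factorizations}

\sssec{}\label{mf}
Let $f\in Q$, possibly zero. A \emph{matrix factorization} of $f$ of size $s\ge1$ is a $\mathbb Z/2$-graded module $M=M^0\oplus M^1$, with both summands free of rank $s$, together with an odd endomorphism $d_M$ such that $d_M^2=f\cdot\id$. It is \emph{reduced} if $d_M(M)\subseteq\m M$.

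The graded commutator with $d_M$ is a differential on the algebra $\End(M)$. An ideal $J$ \emph{kills} $M$ if $g\cdot\id$ is a boundary for every $g\in J$. Base change along a local homomorphism preserves the size, reducedness, and the property of being killed by an ideal.

\sssec{}\label{tjurina}
Suppose that $Q=k[[x_1,\dots,x_n]]$. Then $M$ is killed by the Tjurina ideal
\[
 \mathfrak t(f):=(f,\partial_1f,\dots,\partial_nf).
\]
Indeed, either component of $d_M$ is a null-homotopy for $f$, and $\partial_id_M$ is a null-homotopy for $\partial_if$.

\sssec{}\label{eisenbud}
Let $0\ne f\in\m$. We use the following results of \cite{eis}, which also hold in the graded setting. A nonzero maximal Cohen--Macaulay $Q/(f)$-module $N$ without free summands is the cokernel of one component $\phi$ of a reduced matrix factorization of $f$. The minimal resolution of a bounded coherent complex which is not perfect is eventually given by a reduced matrix factorization.

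If $f$ is prime, then $\det\phi$ is a unit times $f^{\rk N}$. Since $\det\phi\in\m^s$, we get
\begin{equation}\label{rank}
 s\le\ord(f)\cdot\rk N.
\end{equation}

\begin{lem}\label{koszul map}
Let $M$ be a reduced matrix factorization of size $s$, killed by $(g_1,\dots,g_n)$. There are a minimal complex $C$ in degrees $[-n,0]$, with all terms of rank $2s^2$, and a chain map $\varphi:\Kos(g)\to C$ such that $\varphi(1)\notin\m C^0$.
\end{lem}

\begin{proof}
View $\End(M)$ as a $\mathbb Z$-graded two-periodic complex. It is minimal, and its terms have rank $2s^2$. Choose odd endomorphisms $h_i$ with $d_Mh_i+h_id_M=g_i\cdot\id$. Send the basis element of $\Kos(g)$ indexed by $i_1<\dots<i_j$ to $h_{i_1}\cdots h_{i_j}$, and send $1$ to $\id$. By the Leibniz rule, this is a chain map. Take for $C$ the brutal truncation of $\End(M)$ to the degrees $[-n,0]$.
\end{proof}

\ssec{Integral closures and multiplicities}

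\sssec{}\label{closure}
We refer to \cite{hs} for the following facts. An $\m$-primary ideal $J$ contains a parameter ideal $(g_1,\dots,g_n)$ with the same integral closure, called a \emph{minimal reduction} of $J$. Its colength is $e(J)$, and the $g_i$ can be taken to be general linear combinations of given generators of $J$. One has $I\subseteq\overline J$ if and only if $IV\subseteq JV$ for every local homomorphism from $Q$ to a discrete valuation ring $V$.

\sssec{}
Let $I$ be $\m$-primary, and let $Z\to\Spec Q$ be projective and birational, with $Z$ normal and $I\cO_Z=\cO_Z(-D)$ invertible. Then, by \cite[\S4.3]{fulton},
\begin{equation}\label{multiplicity}
 e(I)=\sum_\Gamma\ord_\Gamma(D)\cdot\bigl(\cO_Z(-D)^{n-1}\cdot\Gamma\bigr).
\end{equation}
The sum runs over the irreducible components of the closed fiber, which are projective $k$-varieties of dimension $n-1$.

\begin{lem}\label{splitting}
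Let $Y$ be a regular integral scheme of finite type over $Q$, and $\tau:Z\to Y$ a proper birational morphism with $Z$ normal. Then $\cO_Y\to R\tau_*\cO_Z$ has a retraction in the derived category of $Y$.
\end{lem}

\begin{proof}
The complex $\tau^!\cO_Y$ lies in degrees $\ge0$. Let $\omega$ be its cohomology sheaf in degree $0$. Regular local rings are pseudo-rational \cite[\S4]{lt}, so the trace $\tau_*\omega\to\cO_Y$ is an isomorphism. The section of $\omega$ with trace $1$ defines a map $\cO_Z\to\omega\to\tau^!\cO_Y$. Its adjoint $R\tau_*\cO_Z\to\cO_Y$ is a retraction.
\end{proof}

\section{An extremal problem for polynomials}

For a finite set $\Sigma$ of positive integers and $0\le r<|\Sigma|$, put
\[
 \lambda_r(\Sigma):=\max_{\chi}\ \frac{|\chi(0)|}{\sum_{j\in\Sigma}|\chi(j)|},
\]
where $\chi$ runs over the nonzero real polynomials of degree at most $r$. In this section we locate the maximum and estimate it.

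\ssec{Extremal polynomials}

\begin{lem}\label{extremal}
The maximum is attained by a polynomial $\chi(t)=\prod_{i=1}^r(z_i-t)$ with all $z_i\in\Sigma$.
\end{lem}

\begin{proof}
The denominator is a norm on the space of polynomials of degree at most $r$. The linear form $\chi\mapsto\chi(0)$ attains its maximum on the unit ball at an extreme point $\chi$. It suffices to show that $\chi$ has $r$ zeros in $\Sigma$.

Suppose it has fewer. The polynomials of degree at most $r$ which vanish at these zeros form a space of dimension at least $2$. This space contains some $\eta\ne0$ with $\sum_{j\in\Sigma}\operatorname{sign}(\chi(j))\,\eta(j)=0$. For small $\epsilon>0$, both $\chi+\epsilon\eta$ and $\chi-\epsilon\eta$ then have norm $1$, so $\chi$ is not extreme.
\end{proof}

\ssec{Discrete Chebyshev polynomials}

\sssec{}\label{gram}
Let $0\le r<N$ and let $\Delta$ be the forward difference operator. The polynomials
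\[
 p_r(t)=r!\,\Delta^r\left[\binom tr\binom{t-N}{r}\right]
\]
have degree $r$, are orthogonal on $\{0,\dots,N-1\}$, and satisfy
\[
 \sum_{t=0}^{N-1}p_r(t)^2=\frac{N}{2r+1}\prod_{j=1}^r(N^2-j^2).
\]
See \cite[\S2.8]{szego}. In the expansion of $\Delta^r$ at $t=-1$, only the term with argument $-1$ is nonzero, because $\binom tr$ vanishes at $0,\dots,r-1$. Hence
\[
 |p_r(-1)|=\prod_{j=1}^r(N+j).
\]

\begin{lem}\label{lambda}
For $N\ge n$, we have
\[
 \lambda_{n-1}(\{1,\dots,N\})\ \ge\ \frac{\sqrt{2n-1}}{N}\prod_{j=1}^{n-1}\left(\frac{N+j}{N-j}\right)^{1/2}.
\]
\end{lem}

\begin{proof}
Take $\chi(t)=p_{n-1}(t-1)$. Use the two formulas above and the Cauchy--Schwarz inequality $\bigl(\sum_j|\chi(j)|\bigr)^2\le N\sum_j\chi(j)^2$.
\end{proof}

\section{Complexes receiving a Koszul complex}

The goal of this section is to bound from below the ranks of any complex $C$ as in Lemma \ref{koszul map}. We assume $n\ge2$.

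\ssec{The Koszul complex on the blow-up}

\sssec{}
Let $Y\to\Spec Q$ be the blow-up of $\m$. It is regular, with exceptional divisor $E=\bP^{n-1}_k$. A regular system of parameters embeds $Y$ in $\bP^{n-1}_Q$, and $\cO_Y(1)=\m\cO_Y=\cO_Y(-E)$. In particular, there are inclusions $\cO_Y(j+1)\subset\cO_Y(j)$ with quotient $\cO_E(j)$.

\begin{lem}\label{null}
Let $g_1,\dots,g_n\in\m$ satisfy $\m^b\subseteq\overline{(g_1,\dots,g_n)}$. Then the morphism
\[
 \cO_Y\to\cO_Y(-nb)\otimes_Q\Kos(g),\qquad 1\mapsto1\otimes1,
\]
is zero in the derived category of $Y$.
\end{lem}

\begin{proof}
Let $\tau:Z\to Y$ be the normalized blow-up of $(g)\cO_Y$, and write $(g)\cO_Z=\cO_Z(-D)$. The hypothesis gives $0\le D\le b\,\tau^*E$.

The $g_i$ define a surjection $\cO_Z(D)^{\oplus n}\to\cO_Z$. Its Koszul complex $\mathcal K$ is exact, and has $\bigwedge^i(Q^n)\otimes_Q\cO_Z(iD)$ in degree $-i$. We have inclusions of complexes
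\[
 \cO_Z\subset\mathcal K\subset\cO_Z(nb\,\tau^*E)\otimes_Q\Kos(g).
\]
Thus the morphism of the lemma vanishes after pullback to $Z$. By adjunction and the projection formula, its composite with
\[
 \cO_Y(-nb)\otimes\Kos(g)\to\cO_Y(-nb)\otimes\Kos(g)\otimes R\tau_*\cO_Z
\]
is zero. The last arrow has a retraction by Lemma \ref{splitting}.
\end{proof}

\ssec{Some vector bundles}

\sssec{}\label{bundles}
We recall a construction from \cite{es}. Multiplication of binary linear forms defines a finite flat morphism $\sigma:(\bP^1_Q)^{n-1}\to\bP^{n-1}_Q$ with $\sigma^*\cO(1)=\cO(1,\dots,1)$. Given positive integers $z_1,\dots,z_{n-1}$, consider the vector bundle
\[
 \sigma_*\cO(z_1-1,\dots,z_{n-1}-1).
\]
Denote by $\cU$ its restriction to $Y$ and by $U$ its restriction to $E$. Set $\chi(t)=\prod_i(z_i-t)$. The K\"unneth formula gives, for every integer $j$,
\begin{equation}\label{table}
 \sum_i h^i\bigl(E,U(-j)\bigr)=|\chi(j)|.
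\end{equation}
It also shows that the cohomology of $U(-j)$ is concentrated in degree $\#\{i:z_i<j\}$.

\begin{lem}\label{lifting}
The restriction map $H^0(Y,\cU)\to H^0(E,U)$ is surjective.
\end{lem}

\begin{proof}
For $j\ge0$ we have $H^1(E,U(j))=0$, so $H^1(Y,\cU(j+1))\to H^1(Y,\cU(j))$ is onto. These groups vanish for $j\gg0$, since $\cO_Y(1)$ is ample. Hence $H^1(Y,\cU(1))=0$.
\end{proof}

\ssec{The main estimate}

\begin{prop}\label{main estimate}
Let $g_1,\dots,g_n\in\m$ satisfy $\m^b\subseteq\overline{(g_1,\dots,g_n)}$. Let $C$ be a minimal complex in degrees $[-n,0]$, and $\varphi:\Kos(g)\to C$ a chain map with $\varphi(1)\notin\m C^0$. Then
\[
 \max_i\,\rk C^i\ \ge\ \lambda_{n-1}(\{1,\dots,nb\}).
\]
\end{prop}

\begin{proof}
Put $N=nb$ and $\beta=\max_i\rk C^i$. Choose $z_1,\dots,z_{n-1}\in\{1,\dots,N\}$ as in Lemma \ref{extremal}, and let $\cU$, $U$ and $\chi$ be as in \ref{bundles}. Set
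\[
 \cV=\cU(-N)/\cU(1),\qquad\cV'=\cU(-N)/\cU.
\]
The exact sequence $0\to U\to\cV\to\cV'\to0$ yields an exact sequence of $Q$-modules of finite length
\begin{equation}\label{les}
 H^{-1}(Y,\cV'\otimes C)\longrightarrow H^0(E,U\otimes C)\overset{\alpha}{\longrightarrow}H^0(Y,\cV\otimes C).
\end{equation}
We bound the length of $\ker\alpha$ from both sides.

\smallskip\noindent\emph{Step 1.}
The ideal $\m$ acts by zero on $\cO_E$, so the differential of $\cO_E\otimes C$ vanishes. As $U$ has no higher cohomology,
\[
 H^0(E,U\otimes C)=H^0(E,U)\otimes_kC^0/\m C^0.
\]
Since $\varphi(1)\notin\m C^0$, the elements $u\otimes\varphi(1)$ with $u\in H^0(E,U)$ form a subspace of dimension $\chi(0)$.

\smallskip\noindent\emph{Step 2.}
This subspace lies in $\ker\alpha$. Indeed, lift $u$ to $\tilde u\in H^0(Y,\cU)$ by Lemma \ref{lifting}. Then $\alpha(u\otimes\varphi(1))$ is the class of the composite
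\[
 \cO_Y\xrightarrow{\ \tilde u\ }\cU\longrightarrow\cU(-N)\otimes\Kos(g)\xrightarrow{\ \varphi\ }\cU(-N)\otimes C\longrightarrow\cV\otimes C.
\]
The second arrow is the morphism of Lemma \ref{null} tensored with $\cU$, so it is zero.

\smallskip\noindent\emph{Step 3.}
The sheaf $\cV'$ has a filtration with graded pieces $U(-j)$, for $1\le j\le N$. The complexes $U(-j)\otimes C$ have zero differential, as in Step 1. By \eqref{table},
\[
 \operatorname{length}H^{-1}(Y,\cV'\otimes C)\le\sum_{j=1}^N\sum_i h^i\bigl(E,U(-j)\bigr)\cdot\rk C^{-1-i}\le\beta\sum_{j=1}^N|\chi(j)|.
\]
Together with \eqref{les} and the first two steps, this gives $\chi(0)\le\beta\sum_{j=1}^N|\chi(j)|$, as required.
\end{proof}

\section{Two lemmas on multiplicities}

The hypothesis of Proposition \ref{main estimate} involves the exponent $b$, whereas vanishing cycles compute a length. This section relates the two.

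\ssec{Cutting down}

An ideal of small multiplicity may fail to contain a small power of $\m$ in its integral closure. The failure disappears on a suitable regular subscheme.

\begin{lem}\label{slice}
Let $J$ be $\m$-primary, and let $b\ge1$ and $1\le m\le n$ be integers with $e(J)<b^{n-m+1}$. There is a regular quotient $Q'$ of $Q$, of dimension $m$, such that $\m^bQ'\subseteq\overline{JQ'}$.
\end{lem}

\begin{proof}
Put $t=n-m$ and $I=J+\m^b$. Let $Z$ be the normalized blow-up of $I\m$, and write
\[
 \cL=I\cO_Z=\cO_Z(-D),\qquad\cH=\m\cO_Z=\cO_Z(-D').
\]
Both line bundles are globally generated, and $\cL\otimes\cH$ is ample. The Cartier divisor $G=bD'-D$ is effective, and $\cL=\cH^{\otimes b}(G)$. Let $h$ be the morphism from the closed fiber of $Z$ to $\bP^{n-1}_k$ defined by $\cH$.

Let $B$ be the closed set of points at which $J\cO_Z\ne I\cO_Z$. It lies in the closed fiber. At a point of $B$, the invertible ideal $I\cO_Z$ must be generated by an element of $\m^b$. Hence $B\cap\Supp G=\varnothing$.

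\smallskip\noindent\emph{Step 1.}
We claim that $\dim h(B)<t$, meaning $B=\varnothing$ when $t=0$. If not, there is an irreducible component $\Gamma$ of the closed fiber which meets $B$ and satisfies $\dim h(\Gamma)\ge t$. Since $\Gamma\not\subset\Supp G$, we have $\ord_\Gamma(D)=b\ord_\Gamma(D')\ge b$.

Consider the nonnegative integers $a_j=(\cH^j\cdot\cL^{n-1-j}\cdot\Gamma)$. The divisor $G$ restricts to an effective divisor on $\Gamma$, and $\cL$ and $\cH$ are nef. Therefore $a_j\ge b\,a_{j+1}$. As $\dim h(\Gamma)\ge t$, the class $\cH^t\cdot\Gamma$ is represented by a nonzero effective cycle, so that
\[
 \sum_{j=0}^{m-1}\binom{m-1}{j}a_{t+j}=\bigl(\cH^t\cdot(\cL\otimes\cH)^{m-1}\cdot\Gamma\bigr)>0.
\]
It follows that $a_t\ge1$, and hence $a_0\ge b^t$. All the terms of \eqref{multiplicity} are nonnegative, so
\[
 e(J)\ge e(I)\ge\ord_\Gamma(D)\,a_0\ge b^{t+1}.
\]
This contradicts the hypothesis.

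\smallskip\noindent\emph{Step 2.}
By the claim, there are $t$ independent linear forms on $\bP^{n-1}_k$ with no common zero on $h(B)$. Lift them to $y_1,\dots,y_t\in\m$ and put $Q'=Q/(y_1,\dots,y_t)$.

Let $Q'\to V$ be a local homomorphism to a discrete valuation ring. We must show that $\m^bV\subseteq JV$, and may assume $\m V\ne0$. Then $\Spec V\to\Spec Q$ lifts to $Z$. The sections $y_i$ of $\cH$ pull back to zero, so the closed point of $\Spec V$ maps outside $B$. Thus $JV=IV\supseteq\m^bV$.
\end{proof}

\ssec{The Tjurina ideal and the total dimension}

\sssec{}\label{local equation}
Let $X/S$ be as in \ref{setting}, not smooth at $x$, and let $\pi$ be a uniformizer of $\OK$. A regular system of parameters of $X$ at $x$ gives a presentation
\[
 \widehat\cO_{X,x}=P/(F),\qquad P=\OK[[x_1,\dots,x_n]].
\]
Let $f\in k[[x_1,\dots,x_n]]$ be the reduction of $F$. The Deligne--Milnor formula, proved in equal characteristic in \cite[Expos\'e XVI]{sga7} and in general in \cite{bp24}, states that
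\begin{equation}\label{DM}
 \mu=\operatorname{length}P/(F,\partial_1F,\dots,\partial_nF).
\end{equation}

\begin{lem}\label{tjurina bound}
The ideal $\mathfrak t(f)$ is primary to the maximal ideal, and $e(\mathfrak t(f))\le\mu$.
\end{lem}

\begin{proof}
The preimage of $\mathfrak t(f)$ in $P$ is the proper ideal $\mathfrak a=(\pi,F,\partial_1F,\dots,\partial_nF)$. It contains the parameter ideal appearing in \eqref{DM}. This proves the first assertion and shows that $e(\mathfrak a)\le\mu$.

Choose $g_1,\dots,g_n\in\mathfrak a$ lifting the generators of a minimal reduction of $\mathfrak t(f)$. The parameter ideal $\mathfrak b=(\pi,g_1,\dots,g_n)\subseteq\mathfrak a$ has colength $e(\mathfrak t(f))$. It is therefore enough to prove that $\mathfrak a\subseteq\overline{\mathfrak b}$.

Let $P\to V$ be a local homomorphism to a discrete valuation ring, which we may assume complete. Since $k$ is perfect, Cohen's structure theorem presents the $k$-algebra $V/\pi V$ as a quotient of $k'[[u]]$, for some field extension $k'$ of $k$. The map $k[[x_1,\dots,x_n]]\to V/\pi V$ lifts to $k'[[u]]$, by lifting the images of the $x_i$. In the discrete valuation ring $k'[[u]]$, the ideal $\mathfrak t(f)$ and its minimal reduction generate the same ideal. They thus do so in $V/\pi V$, that is, $\mathfrak aV=\mathfrak bV$.
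\end{proof}

\section{The main theorems}

\ssec{Proof of Theorem \ref{thm C}}

\sssec{}
Both parts are trivial for $n=1$, so let $n\ge2$. Assume $\m^b\subseteq\overline J$, and choose a minimal reduction $(g_1,\dots,g_n)$ of $J$. Lemma \ref{koszul map}, Proposition \ref{main estimate} and Lemma \ref{lambda} give
\begin{equation}\label{finite bound}
 2s^2\ \ge\ \frac{\sqrt{2n-1}}{nb}\prod_{j=1}^{n-1}\left(\frac{nb+j}{nb-j}\right)^{1/2}.
\end{equation}
The $j$-th factor of the product is at least $\exp(j/(nb))$. This proves the first inequality of (1).

\sssec{}\label{tensor trick}
Suppose now that $Q$ contains a field, so that $Q=k[[x_1,\dots,x_n]]$. For $r\ge1$, the external tensor power $M^{\boxtimes r}$ is a reduced matrix factorization in $nr$ variables, of size $(2s)^r/2$. It is killed by the sum of the $r$ copies of $J$. The integral closure of this sum contains the $b$-th power of each variable, and hence the $b$-th power of the maximal ideal.

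Applying \eqref{finite bound} to $M^{\boxtimes r}$, we find
\[
 2r\log(2s)\ \ge\ \frac12\sum_{j=1}^{nr-1}\log\frac{b+j/(nr)}{b-j/(nr)}-O(\log r).
\]
Divide by $2r$ and let $r\to\infty$. The function $\log\frac{b+t}{b-t}$ is monotone and integrable on $[0,1)$, so the Riemann sums converge. We obtain $\log(2s)\ge n\log\gamma(b)$, which completes the proof of (1).

\sssec{}
The first assertion of (2) follows by applying (1) to $M\otimes_QQ'$, where $Q'$ is given by Lemma \ref{slice}.

For the second, put $b=\lceil e(J)^{2/n}\rceil$ and $m=\lceil n/2\rceil$. If $e(J)=1$, then $J=\m$ and (1) applies with $b=1$. Otherwise $b\ge2$. As $n-m+1>n/2$, we have $b^{n-m+1}>e(J)$, and so
\[
 2s\ge\gamma(b)^m\ge\exp\bigl(n/(8b)\bigr).
\]
This proves Theorem \ref{thm C}.

\ssec{Proof of Theorem \ref{thm A}}

\sssec{}
If $X$ is smooth at $x$, the categories in question are zero. Otherwise, we use the notation of \ref{local equation}. The schemes $X_s$ and $X_T$ are regular away from the point over $x$, so $\cF$ is not perfect at that point.

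If $\cF$ lives on $X_s$, then \ref{eisenbud} gives a reduced matrix factorization of $f$ over $k[[x_1,\dots,x_n]]$, of size $\size(\cF)$. If $\cF$ lives on $X_T$, with $T=\Spec(\OL)$, it gives a reduced matrix factorization of $F$ over $\OL[[x_1,\dots,x_n]]$. Reducing modulo a uniformizer of $\OL$, we again get a reduced factorization of $f$ of size $\size(\cF)$.

In both cases the factorization is killed by $\mathfrak t(f)$. Theorem \ref{thm A} now follows from Lemma \ref{tjurina bound} and Theorem \ref{thm C}(2).

\begin{cor}
If $n\ge3$, every non-free maximal Cohen--Macaulay module over $\widehat\cO_{X_s,x}$ has rank at least
\[
 \frac{1}{2(1+\mu^{1/n})}\exp\left(\frac{n}{8\lceil\mu^{2/n}\rceil}\right).
\]
\end{cor}

\begin{proof}
This ring is normal, so $f$ is prime. Let $\nu=\ord(f)$. Since $\mathfrak t(f)\subseteq\m^{\nu-1}$, Lemma \ref{tjurina bound} gives $(\nu-1)^n\le\mu$. Remove the free summands of the module, then combine \eqref{rank} with the bound on sizes just obtained.
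\end{proof}

\ssec{Proof of Theorem \ref{thm B}}

\sssec{}
For (1) and (2) we may assume $k$ algebraically closed. A general linear subspace $W\subseteq\mathbb A^n$ of dimension $c$ meets the locus $f=\partial_1f=\dots=\partial_nf=0$ in a set having the origin as an isolated point. Let $Q$ be the completed local ring of $W$ at the origin. A reduced matrix factorization of $f$ restricts to one of the same size over $Q$. By \ref{tjurina}, the restriction is killed by the $\m$-primary ideal $J=\mathfrak t(f)Q$.

\sssec{}
By \ref{closure}, the ideal $J$ has a minimal reduction generated by $c$ polynomials of degree at most $d$. B\'ezout's inequality for an isolated solution \cite[\S12.3]{fulton} gives $e(J)\le d^c$. Part (1) thus follows from Theorem \ref{thm C}(2).

\sssec{}
Suppose that $f$ is homogeneous. Then $J$ is generated by forms of degree at most $\delta$; when $d$ is invertible, this uses Euler's identity. The forms of degree $\delta$ in $J$ have no common zero in $\bP(W)$, so they generate the ideal $\m^\delta\cO_Y$ on the blow-up $Y$ of $\m$. Hence $\m^\delta\subseteq\overline J$, and (2) follows from Theorem \ref{thm C}(1).

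\sssec{}
Finally, let $\mathcal E$ be an ACM bundle as in (3). The graded module $\bigoplus_jH^0(\mathcal E(j))$ is maximal Cohen--Macaulay over the domain $k[x_1,\dots,x_n]/(f)$. If $\mathcal E$ is not a sum of line bundles $\cO(j)$, this module has a nonzero summand without free summands. By \eqref{rank}, we obtain a reduced matrix factorization of $f$ of size at most $d\cdot\rk\mathcal E$. As $c=n$, part (3) follows from (2).

\appendix
\section{Remarks on the dependence on \texorpdfstring{$\mu$}{mu}}\label{appendix}

\ssec{}
A better choice of polynomial would not improve the constant $\gamma(b)$. Indeed, expand $\chi(t+1)$ in the orthogonal basis of \ref{gram}. The Cauchy--Schwarz inequality, together with $\sum_j\chi(j)^2\le\bigl(\sum_j|\chi(j)|\bigr)^2$, gives
\[
 \lambda_{n-1}(\{1,\dots,N\})^2\le\sum_{r=0}^{n-1}\frac{2r+1}{N}\prod_{j=1}^r\frac{N+j}{N-j}\le\frac{n^2}{N}\prod_{j=1}^{n-1}\frac{N+j}{N-j}.
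\]
Thus Lemma \ref{lambda} is sharp up to a polynomial factor.

\ssec{}
On the other hand, a large value of $\mu$ is not in itself an obstacle. The argument still gives an exponential bound if the entries of $d_M$ vanish to a correspondingly high order.

\begin{unthm}
For each integer $b\ge1$ there is a constant $\kappa(b)>1$ with the following property. Let $M$ be a matrix factorization of size $s$ over $k[[x_1,\dots,x_n]]$, killed by an ideal $J$. Suppose that $d_M(M)\subseteq\m^aM$ and $\m^{ab}\subseteq\overline J$ for some integer $a\ge1$. Then $2s\ge\kappa(b)^n$.
\end{unthm}

\begin{proof}
Take a minimal reduction of $J$, and let $C$ and $\varphi$ be as in Lemma \ref{koszul map}. The differential of $C$ has entries in $\m^a$. The sheaves $\widetilde C^{-i}=\cO_Y(-ia)\otimes C^{-i}$ therefore form a complex containing $\cO_Y\otimes C$.

Put $N=nab$ and $\Lambda=na(b+1)$. Assume for the moment that $n\ge2$. Let $\cU$ be any of the bundles of \ref{bundles}, and set $\cV=\cU(-N)/\cU(1)$. The sheaf $U\otimes C^0$, placed in degree $0$, is a subcomplex of $\cV\otimes\widetilde C$. As in Step 2 of the proof of Proposition \ref{main estimate}, its sections $u\otimes\varphi(1)$ vanish in $H^0(Y,\cV\otimes\widetilde C)$. They thus come from $H^{-1}$ of the quotient complex. Filtering that complex by degree and by order of pole, we get
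\[
 \chi(0)\le2s^2\sum_{i=1}^n\ \sum_{j=ia}^{ia+N}h^{i-1}\bigl(E,U(-j)\bigr).
\]

Fix $1\le m\le n-1$ and put $\theta=ma/\Lambda$ and $\Sigma=\{ma,\dots,\Lambda\}$. Take $z_i=ia$ for $i\le m$, and choose the other $n-1-m$ roots in $\Sigma$ as in Lemma \ref{extremal}. If $i\le m$ and $j\ge ia$, then either $j$ is a root of $\chi$ or at least $i$ roots are smaller than $j$. In both cases $h^{i-1}(E,U(-j))=0$. Hence $\chi(0)\le2s^2\sum_{j\in\Sigma}|\chi(j)|$, and so
\[
 2s^2\ \ge\ \frac{m!\,a^m}{\Lambda^m}\,\lambda_{n-1-m}(\Sigma).
\]
The first factor is at least $\theta^m\exp(-m)$. For the second, use the ordinary Chebyshev polynomial of degree $r=n-1-m$ on the interval $[\theta\Lambda,\Lambda]$. It is bounded by $1$ on $\Sigma$, and its absolute value at $0$ is at least
\[
 \frac12\left(\frac{1+\sqrt\theta}{1-\sqrt\theta}\right)^r\ge\frac12\exp\bigl(2r\sqrt\theta\bigr).
\]
Since $|\Sigma|\le\Lambda$, we obtain
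\[
 2s^2\ \ge\ \frac{1}{2\Lambda}\exp\Bigl(2(n-1-m)\sqrt\theta-m(1-\log\theta)\Bigr).
\]

Now let $n$ be arbitrary and fix a rational number $0<\epsilon<1$. External tensor powers of $M$ satisfy the hypotheses with the same $a$ and $b$. Apply the last inequality to sufficiently divisible powers, with $m$ equal to $\epsilon$ times the number of variables, so that $\theta=\epsilon/(b+1)$. Passing to the limit as in \ref{tensor trick} gives
\[
 2\log(2s)\ \ge\ n\Bigl(2(1-\epsilon)\sqrt\theta-\epsilon(1-\log\theta)\Bigr).
\]
The coefficient of $n$ is positive when $\epsilon$ is small enough in terms of $b$.
\end{proof}

\end{document}
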